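\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\fm}{\mathfrak m}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ASL}{\operatorname{ASL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\avg}{\operatorname*{avg}}

\begin{document}
\title[Statistics of directions characterize quasicrystals]{The local statistics of directions characterize lattices and arithmetic quasicrystals}
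\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The directions to the points of a lattice or a quasicrystal have limiting local statistics, by work of Marklof and Str\"ombergsson. We prove a converse for lattices and for quasicrystals defined over number fields, such as the Ammann--Beenker, Penrose and icosahedral ones. If a stationary point process in $\R^d$ has the same local statistics of directions as such a set, then it is almost surely that set, up to affine maps of the physical and internal spaces. No structure is assumed on the process.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Gaps between directions and the inverse problem}
Given a point set in $\R^d$, take the directions to its points within distance $R$ of an observer, and magnify them so that their mean spacing is of order one. The limit as $R\to\infty$ is known for several classes of sets. For $\Z^2$ seen from the origin, the gap distribution was found by Boca, Cobeli and Zaharescu \cite{BCZ}. Marklof and Str\"ombergsson treated all lattices and observers in \cite{MS10}; for a generic observer in the plane, the gap distribution is the one found by Elkies and McMullen \cite{EM} for $\sqrt N$ modulo one. Cut-and-project sets were treated in \cite{MS14,MS15}, and the limit measures were classified by R\"uhr, Smilansky and Weiss \cite{RSW}. Hammarhjelm, Str\"ombergsson and Yu \cite{HSY} computed the tail of the gap distribution for quasicrystals over real quadratic fields, seen from a vertex. Its leading coefficient involves both the zeta function of the field and the geometry of the window.

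All these results start from the point set and arrive at the statistics. The numerical study of Baake, G\"otze, Huck and Jakobi \cite{BGHJ}, which prompted \cite{MS15}, had the opposite purpose: to use the statistics of directions as a measure of order. This leads to the following question. \emph{If a point set has the statistics of a given quasicrystal, must it be that quasicrystal?} The same question for the diffraction measure has a negative answer, even among cut-and-project sets \cite{BG07}, and spectral characterizations of such sets require further hypotheses such as the Meyer property \cite{BLM}.

Some homogeneity must be assumed, since points can be slid along their rays by $o(R)$ without affecting the limit. We show that stationarity is enough.

\subsection{The limit process for arithmetic cut-and-project sets}
Fix $d\geq2$, put $n=d-1$, and write points of $\R^d$ as $p=(x,y)$ with $x\in\R$ and $y\in\R^n$. Let $K\subset\R$ be a number field. Write its adele ring as $\A=\R\times\A'$, where the first factor is the given real place, and write $\alpha'$ for the image of $\alpha\in K$ in $\A'$. With $\ASL_d$ the group of affine maps of determinant one, let
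\[
X=\{gK^d: g\in\ASL_d(\A)\}=\ASL_d(\A)/\ASL_d(K),
\]
and let $\mu$ be the invariant probability measure on $X$.

A \emph{window} is a nonempty compact set $W\subset\A'^d$ which is the closure of its interior, has null boundary, and is invariant under translation by an open subgroup of the finite part of $\A'^d$. We fix a window, and for $\Lambda\in X$ we set
\[
\cP(\Lambda)=\{p\in\R^d:(p,w)\in\Lambda\text{ for some }w\in W\}.
\]
These are cut-and-project sets for the Minkowski embedding of $\mathcal O_K^d$, up to scale, with a Euclidean window that may depend on a congruence class; see Section \ref{sec:ex}. All of them have density $c=\vol'(W)$, where $\vol'$ is the Haar measure on $\A'^d$ for which $\A^d/K^d$ has volume one. Let $\nu$ be the law of $\cP(\Lambda)$ when $\Lambda$ has law $\mu$.

Let $\Xi$ be a point process in $\R^d$ and let $k\in\SO(d)$ be an independent uniform rotation. The local statistics of directions are described by the point process
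\[
\Theta_R=\sum_{\substack{p=(x,y)\in k\Xi\\ x>0,\ |p|\leq R}}\delta_{R^{d/n}y/x}
\]
in $\R^n$. For $d=2$ it lists the magnified angles near a random direction, and so encodes the joint distributions of consecutive gaps. We also use the rescaled set
\[
\Xi_R=a_Rk\,\Xi,\qquad a_R(x,y)=(R^{-1}x,R^{1/n}y),
\]
which records the positions of the points in a long thin tube. For a configuration $\zeta$ and $r>0$, put
\[
S_r(\zeta)=\sum_{(x,y)\in\zeta,\ 0<x\leq r}\delta_{y/x}.
\]
Finally let $\Theta=S_1(\zeta)$, where $\zeta$ has law $\nu$. This is the limit process of \cite{MS10,MS15} for a generic observer.

\subsection{Main result; rigidity}

\begin{thm}\label{main}
Let $\Xi$ be a stationary simple point process in $\R^d$ of intensity $c$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\Theta_R\to\Theta$ in distribution as $R\to\infty$.
\item[(ii)] The law of $\Xi_R$ tends to $\nu$ along some sequence $R\to\infty$.
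\item[(iii)] Almost surely, $\Xi=\cP(\Lambda)$ for some $\Lambda\in X$.
\end{enumerate}
\end{thm}

That (iii) implies (i) and (ii) is the known direction. The new assertions are (i)$\Rightarrow$(ii)$\Rightarrow$(iii). The condition on the intensity only fixes the mean spacing, and is achieved by a dilation. We assume neither uniform discreteness, nor ergodicity, nor any moment beyond the first.

\begin{remark}
Limits of $\Xi_R$ are the point processes from which the Boltzmann--Grad limit of the Lorentz gas is built \cite{MS24}. By (ii)$\Rightarrow$(iii), a stationary scatterer configuration has the limit process of a lattice only if it is a lattice, and likewise for the Penrose quasicrystal.
\end{remark}

\subsection{A local-to-global theorem for tubes}\label{sec:tubes}
Two points that are close to each other almost never lie in the same thin tube. Hence (ii) gives no direct information about any bounded part of $\Xi$. This difficulty is overcome by a deterministic theorem: a set which resembles the quasicrystal in most tubes is close to a single projective image of it.

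Let $\Sigma=[0,1]\times\R^n$ and $\Omega_T=\{(x,y)\in\Sigma:|y|<T\}$. A \emph{configuration} is a locally finite counting measure $\omega$ on $\Sigma$; we use the vague topology. A \emph{line} is a map $\ell(x)=a+bx$ with $(a,b)\in\R^{2n}$. Put
\[
\cB_T=\{\ell:|\ell(0)|<T,\ |\ell(1)|<T\},\qquad
\omega_\ell=\{(x,y-\ell(x)):(x,y)\in\omega\}.
\]
We call $(x,y-\ell(x))$ the \emph{tube coordinates} along $\ell$.

Let $\nu_\Sigma$ be the law of $\cP(\Lambda)\cap\Sigma$. Fix a radial function $\psi\geq0$ in $C_c(\R^n)$ with integral one, and set $F_0(\omega)=\sum_{(x,y)\in\omega}\psi(y)$. Fix continuous functions $F_1,F_2,\ldots$ of configurations, with values in $[0,1]$, which determine weak convergence of laws. Define
\[
\Delta(\omega,T)=\sum_{j\geq0}2^{-j}\Bigl|\avg_{\ell\in\cB_T}F_j(\omega_\ell)-\nu_\Sigma(F_j)\Bigr|.
\]
Thus $\Delta$ is small when the view from a random tube has nearly the right law and the right mean density.

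A \emph{model} is a pair $(\Pi,g')\in\SL_{d+1}(\R)\times\ASL_d(\A')$. For $m\in K^d$ let $z(m)$ be the last coordinate of $\Pi(m,1)$. If $z(m)\neq0$, write
\[
\Pi(m,1)=z(m)(\tilde p,1),\qquad w=g'm,
\]
and call $(\tilde p,w)$ the \emph{model point} with \emph{label} $m$. Let $h(p)$ be the last coordinate of $\Pi^{-1}(p,1)$. Then $h$ is affine and $h(\tilde p)z(m)=1$. If $h\equiv1$, the model points form an element of $X$.

Fix a proper metric on $\A'^d$. Write $|w|$ for the distance from $w$ to $0$, and $W^\eta$ for the closed $\eta$-neighbourhood of $W$. A model \emph{$\eta$-fits $\omega$ at level $T$} if $|h-1|\leq\eta$ on $\Omega_T$, and if for all but at most $\eta T^n$ points $(x,y)$ of $\omega$ in $\Omega_T$ there is a model point $(\tilde x,\tilde y,w)$ with
\begin{equation}\label{fit}
|x-\tilde x|\leq\eta/T,\qquad|y-\tilde y|\leq\eta,\qquad w\in W^\eta.
\end{equation}

\begin{thm}\label{tubes}
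For every $\eta>0$ there are $\varepsilon>0$ and $T_*$ with the following property. If $T\geq T_*$ and $\Delta(\omega,T)\leq\varepsilon$, then some model $\eta$-fits $\omega$ at level $T/16$.
\end{thm}

Projective maps appear because they send lines to lines, so that those close to the identity are not detected by the hypothesis.

The implication (i)$\Rightarrow$(ii) uses Ratner's measure classification \cite{Ra91}, in the manner of her work on joinings \cite{Ra83}. Theorem \ref{tubes} is proved by growing a model from a bounded seed, doubling the level and correcting the errors at each step. Its formulation is modelled on tests of polynomials along lines \cite{RS}. The second moment argument in Lemma \ref{lem:det} is of the kind used by Davidson for line processes \cite{Da} and by Roth for Heilbronn's problem \cite{Ro}.

\subsection{Examples}\label{sec:ex}
For $K=\Q$ and $W=\widehat\Z^d$, the sets $\cP(\Lambda)$ are the affine lattices of covolume one. When $d=2$, the gap distribution of $\Theta$ is that of Elkies and McMullen.

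\begin{cor}
An ergodic stationary simple point process of intensity one has the local statistics of directions of a generically shifted lattice if and only if it is a uniformly random translate of a fixed lattice.
\end{cor}

Indeed, the underlying lattice is unchanged by translations, so it is constant by ergodicity.

Next let $d=2$, let $K$ be real quadratic, and let $W=\mathcal W\times\widehat{\mathcal O}_K^2$ with $\mathcal W\subset\R^2$. This gives the sets $\cP(\mathcal W,\cL_K)$ of \cite{HSY}, which include the vertex sets of the Ammann--Beenker, shield and T\"ubingen triangle tilings. By strong approximation, (iii) says that $\Xi$ is an image under $\ASL_2(\R)$ of $\cP(g\mathcal W,\cL_K)$, for some $g\in\ASL_2(\R)$. Thus the statistics determine the field and the affine shape of the window.

The rhombic Penrose vertex sets arise for $K=\Q(\sqrt5)$, with a pentagon depending on a residue class modulo $5$. Planar cyclotomic model sets and the icosahedral model sets in $\R^3$ are also covered; see \cite[Ch.~7]{BG13}.

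\begin{remark}
Three questions are left open. We use all the local statistics, and do not know whether the distribution of a single gap suffices. Our observer is generic, whereas in \cite{HSY} it is a vertex. We also do not treat the schemes in \cite{RSW} whose rank over $K$ exceeds $d$, except as candidates for $\Xi$.
\end{remark}

\section{Preliminaries}

\subsection{Determinants}
For a tuple $J$ of $d+1$ points $p_j$, let $[p_J]$ be the determinant of the vectors $(p_j,1)$. We use the same notation over $K$ and $\A'$. Since $K$ is discrete in $\A$,
\begin{equation}\label{discrete}
\{\alpha\in K:\alpha'\in C\}\text{ is closed and discrete in $\R$, for each compact }C\subset\A'.
\end{equation}
Let $\cD$ be this set when $C$ consists of the determinants of all tuples in $W^1$. For points $(p_j,w_j)$ of $\Lambda\in X$ we have $[p_J]\in K$ and $[p_J]'=[w_J]$. Hence all determinants of tuples in $\cP(\Lambda)$ lie in $\cD$. For model points with labels $m_j$ we have
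\begin{equation}\label{dets}
[\tilde p_J]=[m_J]\prod_{j\in J}h(\tilde p_j),\qquad[w_J]=[m_J]'.
\end{equation}
Passing to tube coordinates does not change determinants.

\subsection{The space of lattices}
The window is invariant under a compact open subgroup of the finite part of $\ASL_d(\A)$. By strong approximation, the map $\Lambda\mapsto\cP(\Lambda)$ therefore factors through $H/\Gamma$, where
\[
H=\ASL_d(K\otimes\R)=\ASL_d(\R)\times H'
\]
and $\Gamma$ is a congruence lattice. Let $U$ be the group of shears $u_b(x,y)=(x,y+bx)$, $b\in\R^n$.

\begin{lem}\label{lem:facts}
\begin{enumerate}
\item[(a)] If $\Lambda\in X$ and $E\subset\A'^d$ is compact with null boundary, then $\{p:(p,w)\in\Lambda,\ w\in E\}$ has density $\vol'(E)$.
\item[(b)] For almost every $\Lambda$, the coordinate $x$ is injective on $\Lambda$, and
\[
\frac1{\vol\{|y|\leq A\}}\sum_{\substack{(x,y,w)\in\Lambda\\ x\in[0,1],\ |y|\leq A,\ w\in W}}\delta_{(x,w)}\longrightarrow dx\times\vol'|_W\qquad(A\to\infty).
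\]
\item[(c)] The measure $\mu$ is ergodic under $U$.
\end{enumerate}
\end{lem}

\begin{proof}
As $K$ is dense in $\A'$, the group $\R^d$ has dense image in the compact group $\A^d/(\Lambda-\Lambda)$. It thus acts uniquely ergodically, which gives (a). Almost surely no nonzero vector of $\Lambda-\Lambda$ has $x=0$, and no nontrivial character of the compact group is trivial on the $y$-translations, since each is a countable union of null conditions. Then the $y$-translations also act uniquely ergodically, which gives (b). By the Mautner phenomenon, a $U$-invariant function in $L^2(\mu)$ is $\ASL_d(\R)$-invariant. It is constant because $\ASL_d(K)$ is dense in $\ASL_d(\A')$.
\end{proof}

\subsection{Averages over lines}
We call a sequence $(\omega_i,T_i)$ \emph{equidistributed} if $T_i\to\infty$ and $\Delta(\omega_i,T_i)\to0$. We often omit the index $i$.

\begin{lem}\label{lem:equi}
Let $(\omega_i,T_i)$ be equidistributed, and let $\ell$ be uniform in $\cB_T$. Then $F_0(\omega_\ell)$ is uniformly integrable, and the law of $(\ell/T,\omega_\ell)$ tends to the product of the uniform law on $\cB_1$ and $\nu_\Sigma$. Moreover,
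\[
T^{-n}\sum_{(x,y)\in\omega}\delta_{(x,y/T)}\longrightarrow c\,dx\,dY\quad\text{vaguely on }\Omega_1.
\]
\end{lem}

\begin{proof}
The nonnegative variables $F_0(\omega_\ell)$ converge in law, and their means converge to the mean of the limit. So they are uniformly integrable. In any limit of $(\ell/T,\omega_\ell)$, the conditional laws of the second coordinate given the first are $U$-invariant and average to $\nu_\Sigma$. By ergodicity they equal $\nu_\Sigma$.

For $f\in C[0,1]$ and $\phi\in C_c(\cB_1)$ it follows that
\[
T^{-2n}\int\phi(\ell/T)\sum_{(x,y)\in\omega}f(x)\psi(y-\ell(x))\,d\ell\longrightarrow c\int f\int\phi.
\]
Put $\phi^\sharp(x,Y)=\int\phi(Y-bx,b)\,db$. The left side equals
\[
T^{-n}\sum_{(x,y)\in\omega}f(x)\bigl(\phi^\sharp(x,y/T)+o(1)\bigr),
\]
where the error is uniform and vanishes outside a compact subset of $\Omega_1$. For fixed $x$, every compactly supported continuous function on $\{|Y|<1\}$ is of the form $\phi^\sharp(x,\cdot)$. Taking $f,\phi\geq0$ shows that the rescaled measures are locally bounded. A fine partition of unity in $x$ then identifies their limit.
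\end{proof}

We also record two facts about $\Delta$. By the mean ergodic theorem,
\begin{equation}\label{meanerg}
\int\Delta(\omega,T_1)\,d\nu_\Sigma(\omega)\to0\qquad(T_1\to\infty).
\end{equation}
For $t\geq2T_1$ we have
\begin{equation}\label{sandwich}
\Delta(\omega,t)\ll\avg_{\ell\in\cB_{t+T_1}}\Delta(\omega_\ell,T_1)+T_1/t.
\end{equation}
Indeed, since $F_j\geq0$, the integral of $F_j(\omega_\ell)$ over $\cB_t$ lies between the integrals over $\cB_{t-T_1}$ and $\cB_{t+T_1}$ of its average over $\ell+\cB_{T_1}$.

\section{From directions to tubes}

The process $\Theta_R$ forgets the distances to the points. In this section we recover them by comparing different radii.

\begin{lem}\label{lem:join}
There is $t_0>1$ with the following property. Let $0<r<s<t_0r$, and let $(\Lambda_1,\Lambda_2)$ be a random pair in $(H/\Gamma)^2$ whose law is invariant under the diagonal action of $U$ and has both marginals equal to $\mu$. Put $P_j=\cP(\Lambda_j)$. If $S_r(P_1)\leq S_s(P_2)$ almost surely, then $P_1=P_2$ almost surely.
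\end{lem}

\begin{proof}
By Lemma \ref{lem:facts}(c) we may assume that the law is ergodic. By Ratner's theorem \cite{Ra91}, it is then carried by a single orbit of its stabilizer $L\subset H\times H$. Since the marginals equal $\mu$, the Lie algebra $\mathfrak l$ of $L$ projects onto the Lie algebra of each factor.

Let $\mathfrak p=\mathfrak{sl}_d(\R)\ltimes\R^d$. Its only ideals are $0$, $\R^d$ and $\mathfrak p$. The ideal $\mathfrak i=\mathfrak l\cap(\mathfrak p\oplus\mathfrak p)$ of $\mathfrak l$ projects in each factor to an ideal of $\mathfrak p$ containing the Lie algebra of $U$, hence onto $\mathfrak p$.

If one of these two projections had a kernel, the law would be invariant under translating one of $P_1,P_2$ alone. This is impossible, because almost every such translation destroys all coincidences of slopes. So $\mathfrak i$ is the graph of an automorphism of $\mathfrak p$, which restricts to a linear automorphism $\gamma$ of $\R^d$. Thus $(P_1+v,P_2+\gamma v)$ has the law of $(P_1,P_2)$ for each $v\in\R^d$. Almost surely, it satisfies the hypothesis for almost every $v$.

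Fix $p\in P_1$. For almost every $v$ such that $p+v$ has first coordinate in $(0,r]$, there is $q\in P_2$ such that $q+\gamma v$ is parallel to $p+v$ and has first coordinate in $(0,s]$. For a given $q$, the polynomial $(p+v)\wedge(q+\gamma v)$ can vanish on a set of positive measure only if it vanishes identically. That happens only if $\gamma$ is a scalar $t$ and $q=tp$. As $P_2$ is countable, we obtain
\[
tP_1\subset P_2,\qquad0<t\leq s/r.
\]
Both sets have density $c$, so $t\geq1$.

Fix $\alpha\neq0$ which occurs as a determinant in $\cP(\Lambda)$ with positive probability, and hence almost surely by ergodicity. Then $\alpha$ and $t^d\alpha$ lie in the discrete set $\cD$. This forces $t=1$ if $t_0$ is close enough to $1$.
\end{proof}

\begin{prop}\label{prop:sector}
Condition \textup{(i)} holds if and only if the law of $\Xi_R$ tends to $\nu$ as $R\to\infty$.
\end{prop}

\begin{proof}
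The processes $\Xi_R$ are stationary of intensity $c$, hence tight. Let $\zeta$ be a limit along a sequence. It is stationary of intensity at most $c$. It is also $U$-invariant, since $u_b=\lim a_Rk_Ra_R^{-1}$ for suitable rotations $k_R$.

For a ball $B\subset\R^n$, the cone $\{0<x\leq r,\ y/x\in B\}$ is bounded and has null boundary. It differs by volume $o(1)$ from the set where $x>0$, $y/x\in B$ and $|a_R^{-1}p|\leq rR$. Hence $S_r(\zeta)$ is the limit of $\Theta_{rR}$ dilated by $r^{-d/n}$. Taking $r=1$ proves the ``if'' part.

Now assume (i). Since $\nu$ is $a_r$-invariant, $S_r(\zeta)$ has the law of $S_r(\cP(\Lambda))$ for every $r>0$. For each rational $r>0$, choose $\Lambda_r$ according to $\mu$ conditioned on
\[
S_r(\cP(\Lambda_r))=S_r(\zeta),
\]
independently given $\zeta$. The joint law is $U$-invariant and each $\Lambda_r$ has law $\mu$. As $S_r(\zeta)$ increases with $r$, Lemma \ref{lem:join} gives $\cP(\Lambda_r)=\cP(\Lambda_s)$ when $r<s<t_0r$, and hence for all rational $r,s$.

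Thus $S_r(\zeta)=S_r(\cP(\Lambda_1))$ for all rational $r$, so that $\zeta$ and $\cP(\Lambda_1)$ agree on $\{x>0\}$. Both are stationary, so $\zeta$ has law $\nu$.
\end{proof}

\section{Proof of Theorem \ref*{main} using Theorem \ref*{tubes}}

Proposition \ref{prop:sector} gives (i)$\Rightarrow$(ii).

\subsection{Proof that (ii) implies (iii)}
Let $R\to\infty$ along the given sequence, and put $T=R^{d/n}$ and $\omega=\Xi_R\cap\Sigma$. We first show that $\Delta(\omega,T)\to0$ in probability.

For $|b|\leq4T$ we have $u_ba_R=a_Ru_{b/T}$. Write $u_{b/T}=\beta k'$ with $\beta$ upper triangular and $k'\in\SO(d)$. The matrices $g=a_R\beta a_R^{-1}$ stay in a compact subset of $\SL_d(\R)$, and $u_b\Xi_R$ has the law of $g\Xi_R$. By stationarity and the invariance of $\nu$, the law of $\omega_\ell$ tends to $\nu_\Sigma$ uniformly for $\ell\in\cB_{2T}$. Also $\E F_0(\omega_\ell)=c$, which gives uniform integrability. Now \eqref{sandwich} and \eqref{meanerg} yield $\E\Delta(\omega,T)\to0$.

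Fix a small $\eta>0$. By Theorem \ref{tubes}, with probability tending to one some model $\eta$-fits $\omega$ at level $T/16$. Apply $a_R^{-1}$. All but $\eta R^d$ points of $k\Xi$ in the cylinder $\{0\leq x\leq R,\ |y|<R/16\}$ then lie within $o(1)$ of a model point with $w\in W^\eta$. A ball of fixed radius $L$, placed uniformly in the cylinder, contains an exceptional point with probability $O_L(\eta)$.

We use stationarity and \eqref{dets}, and let $R\to\infty$. With probability $1-O_L(\eta)$, the points of $\Xi$ in the ball of radius $L$ about $0$ admit labels $m(p)\in K^d$, and there is $g'\in\ASL_d(\A')$, such that
\[
g'm(p)\in W^\eta,\qquad|[m_J]-[p_J]|\ll_L\eta\quad\text{for all tuples }J.
\]
These events shrink as $\eta$ decreases, so each has probability one. Since $[m_J]\in\cD$, we get $[m_J]=[p_J]$ for all small $\eta$.

If $\Xi$ is nonempty, it almost surely contains affinely independent points $p_0,\ldots,p_d$. By the above, every $p\in\Xi$ has barycentric coordinates in $K^{d+1}$ with respect to them, and its label has the same coordinates. Let $L\to\infty$ and $\eta\to0$, with $\eta$ small enough in terms of $L$, and pass to a subsequence so that $g'm(p_j)\to w_j$. Then $[w_0,\ldots,w_d]=[p_0,\ldots,p_d]'$. Therefore
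\[
\Lambda=\Bigl\{\sum_j(\beta_jp_j,\beta_j'w_j):\beta\in K^{d+1},\ \sum_j\beta_j=1\Bigr\}
\]
belongs to $X$, and $\Xi\subset\cP(\Lambda)$ because $W$ is closed.

The density of $\Xi$ is thus at most $c$. Its mean is $c$, so it equals $c$ almost surely. Suppose that also $\Xi\subset\cP(\Lambda^*)$. Both $\Lambda$ and $\Lambda^*$ project onto the $K$-affine span of $\Xi$, so they differ by some $g\in\ASL_d(\A')$. Lemma \ref{lem:facts}(a) gives $\vol'(W\cap g^{-1}W)=c$. Since $W$ is the closure of its interior, $gW=W$. Hence the set $\cP(\Lambda)$ is determined by $\Xi$. It follows that $\cP(\Lambda)\setminus\Xi$ is a stationary process of density zero, and so it is empty.

\subsection{Proof that (iii) implies (i)}
This direction is essentially contained in \cite{MS10,MS14,MS15}. Choose $\Lambda$ measurably and translate it by a uniform vector in a large ball. This does not change the law of $\cP(\Lambda)$. By unique ergodicity, and since $\partial W$ is null, we may therefore assume that $\Lambda$ is a Haar-uniform translate of $\Lambda-\Lambda$.

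Every $\SL_d(\R)$-orbit in a congruence quotient of $\SL_d(K\otimes\R)$ is dense. By Shah's theorem \cite{Sh}, the translates by $a_R$ of the $\SO(d)$-orbit of a point with dense orbit equidistribute. Hence the law of $a_Rk\Lambda$ in $H/\Gamma$ tends to $\mu$, and that of $\Xi_R$ tends to $\nu$. Proposition \ref{prop:sector} gives (i). \qed

\section{Proof of the local-to-global theorem}

\subsection{Main step}
The goal of this section is the following proposition, which we first show to imply Theorem \ref{tubes}.

\begin{prop}\label{step}
There is $\delta>0$ such that for each $\eta>0$ there are $\varepsilon>0$ and $T_*$ with the following property. Suppose that $T\geq T_*$, that $\Delta(\omega,2T)\leq\varepsilon$, and that some model $\delta$-fits $\omega$ at level $T/2$. Then some model $\eta$-fits $\omega$ at level $T$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{tubes} using Proposition \ref{step}]
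It suffices to treat an equidistributed sequence $(\omega_i,T_i)$. Take $\eta\leq\delta$, and let $\varepsilon,T_*$ be as in the proposition.

For fixed $T_1$, Lemma \ref{lem:equi} shows that the average of $\Delta(\omega_\ell,T_1)$ over $\cB_{3T/4}$ tends to $\int\Delta(\cdot,T_1)\,d\nu_\Sigma$. By \eqref{meanerg} this is as small as we wish when $T_1$ is large. Apply the Hardy--Littlewood maximal inequality on $\R^{2n}$, and then \eqref{sandwich}. We obtain $T_0\geq T_*$ such that, for large $i$, at least half of the lines $\ell_0\in\cB_{T/16}$ satisfy
\begin{equation}\label{alllevels}
\Delta(\omega_{\ell_0},t)\leq\varepsilon\qquad\text{for all }t\in[T_0,T/2].
\end{equation}

Every configuration close enough to some $\cP(\Lambda)\cap\Sigma$ is $\delta$-fitted at level $T_0$, by the model $\Lambda$. Such configurations contain an open set of full $\nu_\Sigma$-measure. So for large $i$ we can choose $\ell_0$ which satisfies \eqref{alllevels} and for which $\omega_{\ell_0}$ is $\delta$-fitted at level $T_0$.

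Repeated use of Proposition \ref{step} gives an $\eta$-fit of $\omega_{\ell_0}$ at some level in $(T/8,T/4]$. Undoing the shear, whose slope is at most $T/8$, gives a $4^n\eta$-fit of $\omega$ at level $T/16$.
\end{proof}

\subsection{Limits of marked tubes}
The constant $\delta<1/2$ will be chosen in Lemma \ref{lem:h}. Suppose that $(\omega_i,2T_i)$ is equidistributed and that a model $\delta$-fits $\omega_i$ at level $T_i/2$. To prove Proposition \ref{step} by contradiction, it suffices to find $\eta$-fits at level $T_i$ along a subsequence.

For $p=(x,y)\in\omega$ and a model point $(\tilde x,\tilde y,w)$, consider
\[
(D_1,D_2,w)=\bigl(T(x-\tilde x),\,y-\tilde y,\,w\bigr),
\]
and define its \emph{size} as $\max(|D_1|,|D_2|,|w|)$. Give each $p$ one model point, its \emph{partner}, as follows. If $p$ is covered by the given fit, take the model point supplied by \eqref{fit}. Otherwise take one whose size is within $1$ of the infimum. Call the resulting triple the \emph{mark} $\fm(p)$, and view it in the one-point compactification $\mathfrak M$ of $\R^d\times\A'^d$.

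Passing to a subsequence and using Lemma \ref{lem:equi}, we arrange the following.
\begin{enumerate}
\item The affine functions $h(x,TY)$ converge to an affine function $h_\infty(x,Y)$, with $|h_\infty-1|\leq\delta$ on $\Omega_{1/2}$.
\item For certain probability measures $\pi_{x,Y}$ on $\mathfrak M$,
\begin{equation}\label{macro}
T^{-n}\sum_{p\in\omega}\delta_{(x,y/T,\fm(p))}\longrightarrow c\,dx\,dY\,\pi_{x,Y}\quad\text{vaguely on }\Omega_2\times\mathfrak M.
\end{equation}
\item For $\ell$ uniform in $\cB_T$, the line $\ell/T$ and the marked configuration $\omega_\ell$ converge jointly in law to a pair $(\lambda,\omega^*)$.
\end{enumerate}
Given $\lambda$, the law of $\omega^*$ is invariant under $y$-translations, and its unmarked points have law $\nu_\Sigma$. We write these points as $\cP(\Lambda)\cap\Sigma$, with $\Lambda$ satisfying Lemma \ref{lem:facts}(b), and write $w_\Lambda(p)$ for the internal coordinate of $p$ in $\Lambda$.

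By Skorokhod's theorem we may take the convergence in (3) to be almost sure. Each point of $\omega^*$ is then the limit of points of $(\omega_i)_\ell$, and we may speak of their partners and labels.

Call $p\in\omega^*$ \emph{locked} if $\fm(p)\neq\infty$. If $\lambda$ has slope $b$, the partners of a locked point converge, in tube coordinates, to
\begin{equation}\label{ptilde}
\tilde p=(x,\,y-e(p)),\qquad e(p)=D_2-bD_1.
\end{equation}
The essential feature is that $p$ and $\tilde p$ have exactly the same first coordinate.

By the ergodic theorem, the limit
\[
\rho=\lim_{A\to\infty}\frac1{\vol\{|y|\leq A\}}\sum_{p\in\omega^*,\ |y|\leq A}\delta_{(x,\fm(p))}
\]
exists. It is a random measure on $[0,1]\times\mathfrak M$ with first marginal $c\,dx$. The next lemma shows that it depends only on $\lambda$.

\begin{lem}\label{lem:det}
Almost surely $\rho=\sigma_\lambda$, where $\sigma_\lambda=c\,dx\,\pi_{x,\lambda(x)}$.
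\end{lem}

\begin{proof}
Let $\phi\in C_c(\cB_1)$ and $f,f'\in C([0,1]\times\mathfrak M)$ be nonnegative. The computation in Lemma \ref{lem:equi}, with uniform integrability and \eqref{macro}, gives $\E[\rho(f)\mid\lambda]=\sigma_\lambda(f)$.

Suppose that the supports of $f$ and $f'$ are separated in $x$. Put $\psi_A(y)=A^{-n}\psi(y/A)$. For points $p,p'$ with first coordinates in these supports,
\[
\int\phi(\ell/T)\,\psi_A(y-\ell(x))\,\psi_A(y'-\ell(x'))\,d\ell=|x-x'|^{-n}\bigl(\phi(\lambda_{pp'})+o(1)\bigr),
\]
where $\lambda_{pp'}$ is the line through $(x,y/T)$ and $(x',y'/T)$. The error is uniform, and vanishes unless both points lie in $\Omega_T$.

Multiply by $T^{-2n}f(x,\fm(p))f'(x',\fm(p'))$ and sum over $p,p'$. The map $\lambda\mapsto(\lambda(x),\lambda(x'))$ has Jacobian $|x-x'|^n$, so by \eqref{macro} the sum tends to $\int\phi(\lambda)\sigma_\lambda(f)\sigma_\lambda(f')\,d\lambda$. Applying Fatou's lemma as $i\to\infty$, and again as $A\to\infty$, we get
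\[
\E[\rho(f)\rho(f')\mid\lambda]\leq\sigma_\lambda(f)\sigma_\lambda(f').
\]
Now split a given $f$ by a partition of unity in $x$ of mesh $\gamma$. Since $\rho$ has first marginal $c\,dx$, pairs of neighbouring pieces contribute $O(\gamma)$ to $\rho(f)^2$. Letting $\gamma\to0$ gives $\E[\rho(f)^2\mid\lambda]\leq\sigma_\lambda(f)^2$. The conditional variance is therefore zero.
\end{proof}

Let $\cL\subset\cB_1$ be the set of $\lambda$ with $\sigma_\lambda\{\fm\neq\infty\}>0$. By stationarity, $\omega^*$ almost surely has no locked point when $\lambda\notin\cL$.

\subsection{The model along a single tube}

\begin{lem}\label{lem:h}
If $\delta$ is small enough in terms of $d$, $K$ and $W$, then $h_\infty$ is constant. Moreover, with positive probability there is an affinely independent tuple $J$ of locked points with $[m_J]=[p_J]$ for all large $i$.
\end{lem}

\begin{proof}
Since $W$ has interior, each $\cP(\Lambda)$ contains affinely independent points $p_0,\ldots,p_d$ together with $p_{d+1}=2p_1-p_0$. By the affine invariance of $\nu$, there are $L$ and $\kappa>0$ such that $\Omega_L$ contains such a pattern with probability at least $\kappa$.

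Condition on $\lambda\in\cB_{1/2}$. By the $\delta$-fit and Lemma \ref{lem:det}, the expected number of points of $\omega^*$ in $\Omega_L$ whose marks violate
\[
|D_1|\leq2\delta,\qquad|D_2|\leq\delta,\qquad w\in W^\delta
\]
is $O_L(\delta)$. So for small $\delta$, with positive probability there is a pattern all of whose marks obey these bounds.

For each tuple $J$ in this pattern and large $i$, equations \eqref{dets} and \eqref{ptilde} show that $[m_J]\in\cD$ and $[m_J]=[p_J]+O_L(\delta)$. Since $[p_J]$ is an element of $\cD$ of size $O_L(1)$, we get $[m_J]=[p_J]$ for small $\delta$. By Cramer's rule, $m_{d+1}=2m_1-m_0$.

Put $h_j=h_\infty(x_j,\lambda(x_j))>0$. The function $z=1/h$ is affine in the label, and $h_j$ is affine in $x_j$. Hence
\[
h_0^{-1}+h_{d+1}^{-1}=2h_1^{-1},\qquad h_0+h_{d+1}=2h_1.
\]
These force $h_0=h_{d+1}$. As $x_0\neq x_{d+1}$, the function $h_\infty$ is constant along $\lambda$. This holds for a set of lines of positive measure, so $h_\infty$ is constant.
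\end{proof}

\begin{lem}\label{lem:tube}
We have $h_\infty=1$. Almost surely on $\{\lambda\in\cL\}$, there are an affine map $e_*:\R\to\R^n$ and $g\in\ASL_d(\A')$ such that
\[
e(p)=e_*(x),\qquad w(p)=g\,w_\Lambda(p)\qquad\text{for every locked point }p=(x,y).
\]
\end{lem}

\begin{proof}
If $\lambda\in\cL$, then for some $C$ the points with marks of size at most $C$ have positive density. They do not lie within bounded distance of finitely many proper affine subspaces on which $x$ is nonconstant. We can therefore choose among them, one at a time, points $p_0,\ldots,p_d$ such that both $(p_j)$ and $(\tilde p_j)$ are affinely independent.

Let $p$ be locked. By \eqref{dets}, the determinants formed from the labels of $p,p_0,\ldots,p_d$ converge in $\R$ and have bounded conjugates. By \eqref{discrete} they are eventually constant. So the barycentric coordinates $\beta\in K^{d+1}$ of the label of $p$ are eventually constant. Since $h_\infty$ is constant, in the limit we obtain
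\[
\tilde p=\sum_j\beta_j\tilde p_j,\qquad w(p)=\sum_j\beta_j'w(p_j).
\]
The first coordinates give $x=\sum\beta_jx_j$. Thus the two points $(p,w_\Lambda(p))$ and $\sum_j(\beta_jp_j,\beta_j'w_\Lambda(p_j))$ of $\Lambda$ have the same first coordinate, and so they coincide.

It follows that $p\mapsto\tilde p$ and $w_\Lambda(p)\mapsto w(p)$ are restrictions of affine maps. The affine function $e$ is bounded on a set of positive density, so it does not depend on $y$. Hence $[\tilde p_J]=[p_J]$, and \eqref{dets} gives $[p_J]=h_\infty^{d+1}[m_J]$ for all locked tuples and large $i$. The last assertion of Lemma \ref{lem:h} now shows that $h_\infty=1$. Then $[w_J]=[p_J]'$, so the internal affine map has determinant one.
\end{proof}

\subsection{Correcting the errors}
By Lemma \ref{lem:tube}, the model passes near every point of a tube in $\cL$, locked or not. However, the model point found in this way might change with the tube. We now rule this out.

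\begin{lem}\label{lem:lock}
For almost every $\lambda\in\cL$ we have $\sigma_\lambda\{\fm=\infty\}=0$.
\end{lem}

\begin{proof}
Consider pairs $(p,s)\in\omega\times\R^n$, and let $\ell(p,s)$ be the line of slope $s$ through $p$. Give these pairs the measure $I=T^{-2n}(\text{counting}\times\text{Lebesgue})$. For a set $E$ of pairs and a ball $B\subset\cB_1$, the change of variables in Lemma \ref{lem:equi} gives
\begin{equation}\label{incid}
I\{(p,s)\in E:\ell(p,s)\in TB\}
=T^{-2n}\int_{TB}\sum_{p\in\omega}\psi(y-\ell(x))\,1_E(p,b_\ell)\,d\ell+o(1),
\end{equation}
where $b_\ell$ is the slope of $\ell$.

For a model point write $(\xi,\upsilon)=p-\tilde p$, in the original coordinates. Given $C>0$ and $\gamma\in(0,1)$, call $(p,s)$ \emph{regular} if exactly one model point satisfies
\begin{equation}\label{reg}
|w|\leq C,\qquad|\xi|\leq\gamma,\qquad|\upsilon-s\xi|\leq3C,
\end{equation}
and if that point has $|\upsilon-s\xi|\leq C$.

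\emph{Most pairs over $\cL$ are regular.} Suppose that $\lambda\in\cL$, and take $p_0,\ldots,p_d$ as in the proof of Lemma \ref{lem:tube}. Any $p\in\omega^*$ has barycentric coordinates $\beta(p)\in K^{d+1}$ with respect to them. The model point with label $\sum\beta_j(p)m_j$ converges in tube coordinates to $(x,y-e_*(x))$, and its internal coordinate converges to $gw_\Lambda(p)$. So it meets the requirements for large $C$ and $i$.

By \eqref{discrete} and \eqref{dets}, the label of any model point satisfying \eqref{reg} has barycentric coordinates in a finite subset of $K^{d+1}$ which is independent of $i$ and $\gamma$. Distinct coordinates $\beta$ give distinct limits $\sum\beta_jx_j$, because $x$ is injective on $\Lambda$. So for small $\gamma$ only $\beta(p)$ occurs, and the pair is regular for large $i$.

Now fix a ball $B$ whose double $2B$ lies in $\cB_1$, and fix $\theta>0$. By \eqref{incid} and uniform integrability, we can choose $C$ and then $\gamma$ so that
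\begin{equation}\label{irreg}
\limsup_{i\to\infty}I\{(p,s)\text{ irregular}:\ell(p,s)\in T\cdot2B\}\leq c\,\vol(2B\setminus\cL)+\theta.
\end{equation}

\emph{Regular pairs rarely have large $T|\xi|$.} Let $(p,s)$ be regular, with $\ell(p,s)\in TB$ and $|\xi|>N/T$. The ball
\[
Q=\{s':|\upsilon-s'\xi|\leq3C\}
\]
contains $s$ and has radius at most $3CT/N$. For $N$ large in terms of $C$ and $B$, all the lines $\ell(p,s')$ with $s'\in Q$ lie in $T\cdot2B$.

If $s'\in Q$ and $|\upsilon-s'\xi|>C$, then $(p,s')$ is irregular, since our model point satisfies \eqref{reg} but not the stronger bound. Such slopes fill at least two thirds of $Q$. Apply the Vitali covering lemma in the variable $s$, and sum over $p$. The regular pairs in question have $I$-measure at most a constant, depending only on $n$, times that of the irregular pairs in \eqref{irreg}.

If $(p,s)$ is regular with $\ell(p,s)\in TB$ and $|\xi|\leq N/T$, then $|s|\leq2T$ gives $|\upsilon|\leq C+2N$. By the choice of partners, the size of $\fm(p)$ is then bounded independently of $i$. Letting $i\to\infty$ in \eqref{macro}, and then $\theta\to0$, we conclude that
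\[
\int_B\sigma_\lambda\{\fm=\infty\}\,d\lambda\ll\vol(2B\setminus\cL).
\]
The lemma follows from the Lebesgue differentiation theorem.
\end{proof}

We will use the following observation twice:
\begin{equation}\label{const}
\parbox{0.82\textwidth}{a measurable function on $\cB_1$ which, for almost every $x$, agrees almost everywhere with a function of $\lambda(x)$, is constant almost everywhere.}
\end{equation}
To see this, use $(\lambda(x_1),\lambda(x_2))$ as coordinates on the convex set $\cB_1$.

By Lemma \ref{lem:lock} we have $1_\cL(\lambda)=\pi_{x,\lambda(x)}\{\fm\neq\infty\}$ for almost all $(x,\lambda)$. The set $\cL$ has positive measure by Lemma \ref{lem:h}, and hence full measure by \eqref{const}. Thus \emph{almost surely every point of $\omega^*$ is locked}.

\subsection{Adjusting the model}

\begin{lem}\label{lem:int}
There is $g_0\in\ASL_d(\A')$ such that, for almost all $(x,Y)\in\Omega_1$, the measure $\pi_{x,Y}$ is concentrated on $\{w\in g_0W\}$.
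\end{lem}

\begin{proof}
By Lemmas \ref{lem:facts}(b) and \ref{lem:tube}, the $(x,w)$-marginal of $\rho$ is $dx\times\vol'|_{gW}$. By Lemma \ref{lem:det}, the measure $c^{-1}\vol'|_{gW}$ is determined by $\lambda$, and it is the $w$-marginal of $\pi_{x,\lambda(x)}$ for almost every $x$. Now apply \eqref{const}.
\end{proof}

A \emph{projective vector field} on $\R^d$ is one of the form $V(q)=v+Mq+\varphi(q)q$, with $v\in\R^d$, $M$ a matrix and $\varphi$ a linear form. These are the fields induced by $\mathfrak{sl}_{d+1}(\R)$.

\begin{lem}\label{lem:proj}
There is a projective vector field $V$ such that, for almost all $(x,Y)\in\Omega_1$, the measure $\pi_{x,Y}$ is concentrated on $\{(D_1,D_2)=V(x,Y)\}$.
\end{lem}

\begin{proof}
By Lemmas \ref{lem:det} and \ref{lem:tube}, for almost every line $\lambda$ of slope $b$ there is an affine map $e_\lambda$ such that $\sigma_\lambda$ is concentrated on $\{D_2-bD_1=e_\lambda(x)\}$. Two slopes through the same point determine $(D_1,D_2)$. By Fubini's theorem there is therefore a measurable field $V=(V_1,V_2)$ with the stated concentration property, and $V_2-bV_1$ is affine along almost every line in $\cB_1$ of slope $b$.

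We check that $V$ is essentially bounded on $\Omega_r$ for $r<1$. Choose $C$ so large that $\{|V|>C\}$ has very small measure in terms of $r$. Let $q\in\Omega_r$, and consider the lines through $q$ with $|b|<1-r$. On their parts at horizontal distance at least $1/4$ from $q$, the coordinates $(x,b)$ have Jacobian bounded below. So at least half of these lines have $|V|\leq C$ on a set of $x$ of measure at least $1/4$. On such a line the affine function $V_2-bV_1$ is $O(C)$ throughout. Two of these slopes are at distance $\gg1-r$, and they give $|V(q)|\ll_rC$ for almost every $q$.

We may now differentiate in the sense of distributions. With $v=(1,b)$ we have $\partial_v^2(V_2-bV_1)=0$ in the interior of $\Omega_r$ for almost all small $b$. The expression is polynomial in $b$, so $v\wedge\partial_v^2V=0$ for all $v\in\R^d$. A quadratic map which sends each $v$ to a multiple of $v$ is a linear form times $v$. Indexing coordinates by $1,\ldots,d$, we get distributions $\varphi_j$ with
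\[
\partial_j\partial_kV^i=\varphi_j\delta_{ik}+\varphi_k\delta_{ij}.
\]
Apply $\partial_l$ and use the symmetry in $k$ and $l$, taking $i=k\neq l$. For $j=l$ this gives $\partial_l\varphi_l=0$. For $j=k$ it gives $2\partial_l\varphi_k=\partial_k\varphi_l$, and exchanging $k$ and $l$ shows that both sides vanish. Hence the $\varphi_j$ are constant, and $V$ is projective.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Let $Z\in\mathfrak{sl}_{d+1}(\R)$ induce $V$. In the coordinates $(x,Y)=(x,y/T)$, a point differs from its partner by $T^{-1}(D_1,D_2)$. Compose $\Pi$ with the projective map given in these coordinates by $\exp(Z/T)$, and replace $g'$ by $g_0^{-1}g'$. This defines a new model.

On bounded sets, the map $\exp(Z/T)$ moves $q$ by $T^{-1}V(q)+O(T^{-2})$ and changes $h$ by a factor $1+O(T^{-1})$. Since $h_\infty=1$, the new function $h$ tends to $1$ uniformly on $\Omega_T$. By \eqref{macro} and Lemmas \ref{lem:int} and \ref{lem:proj}, all but $o(T^n)$ points of $\omega$ in $\Omega_T$ satisfy \eqref{fit} with their moved partners. So the new model $\eta$-fits $\omega$ at level $T$ for all large $i$.
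\end{proof}

This completes the proofs of Theorems \ref{tubes} and \ref{main}.

\section*{Index of notation}
\begin{center}\footnotesize
\begin{tabular}{lll}
$X$, $\mu$, $\cP(\Lambda)$, $\nu$, $c$ & lattices, cut-and-project sets, their law and density & \S1.2\\
$\Theta_R$, $\Xi_R$, $S_r$ & direction process, rescaled set, slope process & \S1.2\\
$\Sigma$, $\Omega_T$, $\cB_T$, $\omega_\ell$ & strip, cylinder, set of lines, view from a tube & \S1.4\\
$\Delta$, $\Pi$, $h$ & discrepancy, projective map of a model, its distortion & \S1.4\\
$[p_J]$, $\cD$ & determinant, discrete set of determinants & \S2.1\\
$\fm$, $\pi_{x,Y}$, $\sigma_\lambda$ & marks, their distribution at a point and on a line & \S5.2\\
$\omega^*$, $\rho$, $\cL$ & limit tube, its empirical measure, lines with locked points & \S5.2
\end{tabular}
\end{center}

\end{document}
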